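\documentclass[a4paper,12pt,oneside,leqno]{amsbook}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\Kh}{\mathrm{Kh}}
\newcommand{\BN}{\mathrm{BN}}
\newcommand{\Tu}{\mathrm{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\title{Khovanov homology and exotic smooth structures on closed four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

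\chapter*{Preface}

Khovanov~\cite{Kho} lifted the Jones polynomial to a homology theory, and
Bar-Natan~\cite{BN} rebuilt that theory out of surfaces. Ozsv\'ath, Rasmussen
and Szab\'o~\cite{ORS} found an odd variant, and Putyra~\cite{Put} derived both
from one complex of chronological cobordisms. His thesis ends by asking for an
extension of this complex to surfaces in four-space, which Migdail and
Wehrli~\cite{MW} supplied up to units. Behind such questions lies the hope that
a finite computation with diagrams can see smooth structures in dimension four.
Since the work of Donaldson~\cite{Don} these have been studied with gauge theory
and Floer theory.

The hope has been realised in stages. Rasmussen's invariant~\cite{Ras}, combined
with Freedman's work~\cite{Fre}, gives an exotic $\mathbb{R}^4$. Hayden and
Sundberg~\cite{HS} detected exotic surfaces in the four-ball. Ren and
Willis~\cite{RW} used the skein lasagna modules of Morrison, Walker and
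Wedrich~\cite{MWW} to detect exotic compact orientable four-manifolds with
non-empty boundary; see~\cite{Man} for a survey. The closed case remained.
Non-orientable closed examples need only classical tools~\cite{CS}, but every
earlier proof known to us that a closed \emph{orientable} four-manifold can have
two smooth structures rests on gauge theory or on holomorphic curves. We give a
proof that uses Khovanov homology instead.

\begin{maintheorem}
For every $n\geq 1$ there are a closed, oriented, aspherical smooth
four-manifold $N$ with word-hyperbolic fundamental group, and closed smooth
four-manifolds $M_0,\dots,M_n$, all homeomorphic to $N\# n\CPb$, such that:
\begin{enumerate}
\item no two of them are diffeomorphic, and for $k\neq l$ no finite cover of
      $M_k$ is diffeomorphic to a finite cover of $M_l$;
\item for each $m\geq 0$ the manifolds $M_k\# m\CPb$ are pairwise
      non-diffeomorphic;
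\item $M_n=N\# n\CPb$, whereas $M_0$ contains no smoothly embedded sphere of
      self-intersection $\pm1$.
\end{enumerate}
\end{maintheorem}

The smooth structures are told apart by the mod~2 Khovanov homology of cables,
on which the even and odd theories agree, and by its Bar-Natan deformation. The
other ingredients are handle calculus, Coxeter groups and Freedman's theorem.

The idea is to close up a manifold with boundary in such a way that its
universal cover is still exhausted by manifolds with boundary that Khovanov
homology can handle. Davis's reflection construction~\cite{Dav} produces covers
exhausted by boundary connected sums. Davis, Hayden, Huang, Ruberman and
Sunukjian~\cite{DHHRS} combined it with the gauge-theoretic adjunction
inequality to find exotic aspherical four-manifolds, and we owe to them the plan
of bounding the genus of surfaces in such a cover. For Khovanov homology there
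is an obstacle. Reflecting the negative definite manifolds of~\cite{RW} creates
positive definite ones, on which the Khovanov genus bounds give nothing. We
avoid this by reflecting a contractible manifold, and only afterwards inserting
the manifold of Ren and Willis, into positively oriented chambers alone. The
universal cover is then negative definite.

The genus bound we need, Theorem~\ref{thm:genus}, is contained in the results of
Ren and Willis. We give a short independent proof over $\F$, based on
categorified Jones--Wenzl projectors, so that the argument can be checked without
skein lasagna modules. We claim no novelty for that bound, nor for the mere
existence of exotic closed four-manifolds. What is new is that Khovanov homology
detects them. Our examples are not simply connected, and the method does not
reach that case.

Chapter~\ref{ch:intro} collects the facts on link homology that we use.
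Chapter~\ref{ch:cables} studies cables of positive knots and proves the genus
bound. Chapter~\ref{ch:refl} builds the manifolds and proves the Main Theorem.
Chapter~\ref{ch:ends} lists what is left open.

\chapter{A brief introduction to Bar-Natan homology}\label{ch:intro}

This chapter fixes notation and states the published results on link homology
that are needed later.

\section{The complex}

Let $R=\F[H]$ with $\deg H=-2$. Let $A=R[x]/(x^2+Hx)$ be the Frobenius algebra
with generators $1$ and $x$ in degrees $1$ and $-1$, and with
\[
\varepsilon(1)=0,\quad \varepsilon(x)=1,\quad
\Delta(1)=1\otimes x+x\otimes 1+H\,1\otimes 1,\quad \Delta(x)=x\otimes x .
\]
Applying $A$ to the cube of resolutions of an oriented diagram $D$ gives a
complex of free graded $R$-modules~\cite{BN}. A vertex $v$ of the cube lies in
homological degree $|v|-n_-$, where $n_-$ is the number of negative crossings.
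We write $\BN^{i,j}(D)$ for the homology. Setting $H=0$ gives the Khovanov
homology $\Kh^{i,j}(D)$ over $\F$. Setting $H=1$ gives singly graded groups
$\Tu^i(D)$. There is an exact sequence
\begin{equation}\label{eq:bock}
\Kh^{-1}(D)\longrightarrow \BN^0(D)\xrightarrow{\ H\ }\BN^0(D)
\longrightarrow \Kh^0(D).
\end{equation}
We denote by $\bar v\in\Kh^0(D)$ the image of $v\in\BN^0(D)$. Note that
$\BN(\emptyset)=R$, and that $\BN(D\sqcup U)=\BN(D)\otimes A$ for a crossingless
circle $U$.

\begin{definition}
A class $v\in\BN^{0,d}(D)$ \emph{represents} $\xi\in\Tu^0(D)$ if it maps to
$\xi$ when $H$ is set to $1$. For $\xi\neq0$, let $q(\xi)$ be the largest degree
$d$ of a representative.
\end{definition}

The module $\BN^0(D)$ is a finite sum of shifted copies of $R$ and of modules
$R/H^m$, and all its degrees have the same parity. Moreover
$\Tu^0(D)=\BN^0(D)/(H-1)$. Hence representatives exist and $q(\xi)$ is finite.

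\begin{lemma}\label{lem:rep}
Let $0\neq\xi\in\Tu^0(D)$.
\begin{enumerate}
\item If $v$ represents $\xi$ and has degree $q(\xi)$, then $\bar v\neq0$.
\item Suppose $\Kh^{-1}(D)=0$. If $u$ and $v$ both represent $\xi$ and
      $\deg v<\deg u$, then $\bar v=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $\bar v=0$, then $v=Hv'$ by~\eqref{eq:bock}, and $v'$ is a representative
of larger degree.

(2) By~\eqref{eq:bock} the module $\BN^0(D)$ is free. A homogeneous element is
therefore determined by its degree and its image in $\Tu^0(D)$. Thus $v=H^ju$
with $j\geq1$.
\end{proof}

\section{Canonical generators}

A movie of an oriented cobordism $\Sigma$ from $D$ to $D'$ induces a chain map
over $R$ of bidegree $(0,\chi(\Sigma))$. We write $\Sigma_*$ for the resulting
maps on $\BN$, $\Kh$ and $\Tu$. Reidemeister moves induce isomorphisms. We never
need the independence of $\Sigma_*$ from the movie.

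For $H=1$ the elements $x$ and $x+1$ are orthogonal idempotents of $A$ with
sum~$1$. Given any orientation $o$ of the link of $D$, label the Seifert circles
of $o$ by these idempotents according to Lee's rule~\cite{Lee}. The result is a
cycle, whose class we denote by $\s_o\in\Tu(D)$. The next theorem is due to Lee
and Rasmussen~\cite{Lee,Ras}; for these coefficients see~\cite{Tur,San}.

\begin{theorem}\label{thm:canon}
Let $D$ be an oriented diagram with writhe $w$ and with $O$ Seifert circles.
\begin{enumerate}
\item The classes $\s_o$ form a basis of $\Tu(D)$. The class $\s_o$ has
      homological degree $0$ whenever $D$ has writhe $w$ in the orientation $o$.
      For the given orientation, $q(\s_o)\geq w-O$.
\item The canonical generators of a split diagram are the products of those of
      its parts. The two generators of a crossingless circle have sum $1$.
\item Suppose every component of $\Sigma$ meets the incoming link. If $o$
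      extends to an orientation of $\Sigma$, inducing $o'$ on the outgoing link,
      then $\Sigma_*\s_o=\s_{o'}$. Otherwise $\Sigma_*\s_o=0$.
\end{enumerate}
\end{theorem}

For the empty link, $\s_o$ means $1\in\F$.

\section{Projectors}

In this section $H=0$. We work in Bar-Natan's category over $\F$ of crossingless
$(n,n)$-tangles and dotted cobordisms. A \emph{flat tangle} is a crossingless
tangle without closed components. Let $1_n$ be the identity tangle, and let $e_i$
be the flat tangle with a cap and a cup in positions $i,i+1$. There is a saddle
$S_i\colon 1_n\to e_i$.

\begin{theorem}[Cooper--Krushkal~\cite{CK}, see also Rozansky~\cite{Roz}]
\label{thm:proj}
For each $n$ there is a complex $P_n=(P^0\to P^1\to P^2\to\cdots)$ such that
$P^0=1_n$, each $P^k$ with $k\geq1$ is a finite sum of flat tangles different
from $1_n$, and stacking $P_n$ with any $e_i$ gives a contractible complex.
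\end{theorem}

\begin{lemma}\label{lem:proj}\leavevmode
\begin{enumerate}
\item Stacking $P_n$ with a braid, all of whose strands are oriented in the same
      direction, gives a complex homotopy equivalent to $P_n$ with no shift of
      homological degree.
\item Every morphism from $1_n$ to a flat tangle $a\neq 1_n$ factors through one
      of the saddles $S_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The complex of a crossing has $1_n$ in homological degree $0$ and $e_i$ in
degree $\pm1$. The second term becomes contractible.

(2) Some arc of $a$ joins adjacent lower endpoints $i,i+1$. By neck cutting, a
morphism $1_n\to a$ is a sum of cobordisms made of possibly dotted discs. The
disc containing this arc also contains the strands $i$ and $i+1$ of $1_n$.
Cutting it along an arc between these two strands writes the cobordism as $S_i$
followed by a union of possibly dotted discs.
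\end{proof}

\chapter{Cables of positive knots}\label{ch:cables}

A surface in the trace of a knot gives a surface in the four-ball bounded by a
cable of that knot. The cable may have arbitrarily many strands, so we need an
estimate that is uniform in their number. Following~\cite{RW}, we obtain it from
a sum of canonical generators and not from a single one.

\section{Basic definitions}

Fix a diagram $D$ of a knot $K$ all of whose crossings are positive. The
crossingless diagram of the unknot is allowed. Let $w$ be its writhe and $g(D)$
the genus of the surface given by Seifert's algorithm, so that $w-O=2g(D)-1$.
Fix an integer $f\leq-1$, and add $w-f$ consecutive negative curls to $D$. The
new diagram has writhe $f$.

Let $K_n$ be the blackboard $n$-cable of the new diagram. It represents $n$
parallel copies of $K$ with framing $f$. Throughout the chapter we write
\[
n=2r+\alpha,\qquad \alpha\in\{0,1\}.
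\]

\begin{definition}
An orientation of $K_n$ is \emph{admissible} if $r+\alpha$ strands follow $K$ and
$r$ strands run against it.
\end{definition}

Every admissible orientation gives $K_n$ the writhe $\alpha f$, so all of them
define the same bigraded complex. Unless we say otherwise, the strands are
oriented alternately, the first one following $K$.

Choose a box on the cable next to the curls. For a complex $a$ of crossingless
$(n,n)$-tangles, let $\CC(a)$ be the total Khovanov complex, with $H=0$, obtained
by inserting $a$ into the box. We shift homological degrees by the same amount
for all $a$, in such a way that $\CC(1_n)$ is the Khovanov complex of $K_n$.

\section{The lowest homology group}

\begin{lemma}\label{lem:terms}\leavevmode
\begin{enumerate}
\item If $a\neq1_n$ is a flat tangle, then the homology of $\CC(a)$ is the
      Khovanov homology, in its usual homological grading, of a split union of an
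      unlink and $K_t$, for some $t<n$.
\item If $n\geq2$, then $\CC(P_n)$ has no homology in degrees $\leq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The closure of $a$ in the annulus consists of some inessential circles and
of $t$ essential ones, where $t<n$ and $t\equiv n\pmod 2$. The inessential
circles bound discs in the annulus, so the link is as stated. Orient the
essential circles alternately and the others arbitrarily. The algebraic number of
strands in the cable is then $\alpha$, so the diagram has writhe $\alpha f$. It
has as many crossings as $K_n$, and hence as many negative crossings.

(2) First grade the complex using the orientation in which all $n$ strands follow
$K$. A cabled curl is isotopic, relative to its ends, to a full twist. By
Lemma~\ref{lem:proj}(1) we may delete all the curls without changing the homology
in any homological degree. What remains is the cable of $D$, which has only
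positive crossings, together with $P_n$, which lies in non-negative degrees. In
this grading, therefore, there is no homology in negative degrees.

The parallel orientation has writhe $n^2f$ and the alternating one has writhe
$\alpha f$. Returning to the alternating orientation thus raises all homological
degrees by $(\alpha-n^2)f/2$. This number is positive, because $n\geq2$ and
$f\leq-1$.
\end{proof}

The link obtained by inserting $e_i$ is isotopic to $K_{n-2}\sqcup U$: retract
the inessential circle along the cable. Let $\Phi_i$ be the cobordism from $K_n$
to $K_{n-2}\sqcup U$ that consists of the saddle $S_i$ followed by this isotopy.
It is oriented, since adjacent strands have opposite orientations, and
$\chi(\Phi_i)=-1$.

\begin{proposition}\label{prop:low}
For all $n\geq0$ and $j<0$ we have $\Kh^j(K_n)=0$. If $n\geq2$, then for every
non-zero $z\in\Kh^0(K_n)$ there is an $i$ with $(\Phi_i)_*z\neq0$.
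\end{proposition}
\begin{proof}
We use induction on $n$. The links $K_0$ and $K_1$ have diagrams without negative
crossings, so let $n\geq2$.

Let $P^+\subset P_n$ be the subcomplex formed by the terms of positive degree.
The complex $\CC(P^+)$ is filtered, with quotients the complexes $\CC(P^k)$,
$k\geq1$, raised by $k$ in degree. Only finitely many $k$ contribute to a given
degree. By Lemma~\ref{lem:terms}(1) and induction, no $\CC(P^k)$ with $k\geq1$
has homology in negative degrees. It follows that $\CC(P^+)$ has no homology in
degrees $\leq0$, and that the projection
\[
H^1\CC(P^+)\longrightarrow H^0\CC(P^1)
\]
is injective. Since $P_n/P^+=1_n$, there is an exact sequence
\[
H^j\CC(P_n)\longrightarrow\Kh^j(K_n)\longrightarrow H^{j+1}\CC(P^+).
\]
The left term vanishes for $j\leq0$ by Lemma~\ref{lem:terms}(2), and the right
term vanishes for $j<0$. This proves the first claim.

For $j=0$ we learn that the differential $1_n\to P^1$ induces an injection
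$\Kh^0(K_n)\to H^0\CC(P^1)$. By Lemma~\ref{lem:proj}(2), each component of this
differential factors through some $S_i$. So the saddles cannot all annihilate
$z$.
\end{proof}

\section{A sum of canonical generators}

Define
\[
\omega_n=\sum_{o\ \text{admissible}}\s_o\in\Tu^0(K_n).
\]
This class is non-zero by Theorem~\ref{thm:canon}(1).

\begin{proposition}\label{prop:omega}
We have $q(\omega_n)\geq \alpha\,(2g(D)-1)+2r$.
\end{proposition}
\begin{proof}
For $n=0$ the class is $1\in\F$, and $q(\omega_0)=0$. For $n=1$ it is the
canonical generator of $K$. After removing the curls,
Theorem~\ref{thm:canon}(1) gives $q(\omega_1)\geq 2g(D)-1$. It remains to show
that $q(\omega_n)\geq q(\omega_{n-2})+2$ for $n\geq2$.

An orientation of $K_n$ extends over $\Phi_i$ exactly when the strands $i$ and
$i+1$ are oppositely oriented. An admissible orientation with this property
amounts to an admissible orientation of $K_{n-2}$ together with either
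orientation of $U$. Parts (2) and (3) of Theorem~\ref{thm:canon} therefore give
\begin{equation}\label{eq:phi}
(\Phi_i)_*\,\omega_n=\omega_{n-2}\otimes 1\qquad\text{for every } i .
\end{equation}

Let $v$ and $u$ represent $\omega_n$ and $\omega_{n-2}$, in degrees
$q(\omega_n)$ and $q(\omega_{n-2})$ respectively. By Lemma~\ref{lem:rep}(1) we
have $\bar v\neq0$, so Proposition~\ref{prop:low} provides an $i$ with
$(\Phi_i)_*\bar v\neq0$. By~\eqref{eq:phi}, the classes $(\Phi_i)_*v$ and
$u\otimes1$ represent the same element of $\Tu^0(K_{n-2}\sqcup U)$. Their degrees
are $q(\omega_n)-1$ and $q(\omega_{n-2})+1$. Since
$\Kh^{-1}(K_{n-2}\sqcup U)=0$, Lemma~\ref{lem:rep}(2) shows that the first degree
is not smaller than the second.
\end{proof}

\section{The genus bound}

The \emph{trace} $X_f(K)$ is the oriented four-manifold obtained from $B^4$ by
attaching a 2-handle along $K$ with framing $f$. The symbol $\natural$ denotes
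the boundary connected sum.

\begin{theorem}[compare~\cite{RW}]\label{thm:genus}
Let $D_1,\dots,D_m$ be positive diagrams of knots $K^1,\dots,K^m$, let
$f_1,\dots,f_m\leq-1$, and put
\[
Z=X_{f_1}(K^1)\,\natural\cdots\natural\,X_{f_m}(K^m).
\]
If a closed, connected, oriented surface $\Sigma$ is smoothly embedded in $Z$ and
represents a generator of the second homology of the first summand, then its
genus $g$ is at least $g(D_1)$.
\end{theorem}
\begin{proof}
The manifold $Z$ is $B^4$ with 2-handles attached along the split union of the
knots. Make $\Sigma$ transverse to the cocores. After an isotopy it meets the
$k$-th handle in $n_k$ parallel copies of the core. Its homology class forces
$n_1=2r_1+1$, and $n_k=2r_k$ for $k>1$. Put $n=\sum n_k$.

The surface $\Sigma_0=\Sigma\cap B^4$ is $\Sigma$ with $n$ discs removed. It is
connected, $\chi(\Sigma_0)=2-2g-n$, and its boundary is the split union
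\[
L=K^1_{n_1}\sqcup\cdots\sqcup K^m_{n_m}.
\]
Reversing $\Sigma$ if necessary, the orientation $o$ of $L$ induced by $\Sigma_0$
is admissible on each cable. Regard $\Sigma_0$ as a cobordism from $L$ to the
empty link.

Let $\omega\in\Tu^0(L)$ be the product of the classes $\omega_{n_k}$ of the
cables. It is the sum of the canonical generators of those orientations that are
admissible on each cable. Only $o$ and its reverse extend over the connected
surface $\Sigma_0$. The reverse is not admissible on the first cable, since $n_1$
is odd. Thus $(\Sigma_0)_*\omega=1$ by Theorem~\ref{thm:canon}(3).

Multiplying the representatives given by Proposition~\ref{prop:omega}, we obtain
a representative of $\omega$ of degree
\[
d\geq 2g(D_1)-1+2\sum r_k=2g(D_1)-2+n .
\]
Its image under $(\Sigma_0)_*$ is a non-zero element of $R$ of degree
$d+\chi(\Sigma_0)$. As $R$ vanishes in positive degrees,
\[
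0\geq d+\chi(\Sigma_0)\geq 2g(D_1)-2g. \qedhere
\]
\end{proof}

\chapter{Closed manifolds built from reflections}\label{ch:refl}

We now construct closed manifolds whose universal covers fall within the scope of
Theorem~\ref{thm:genus}. In dimension four every PL manifold has a compatible
smooth structure, unique up to diffeomorphism~\cite{Cerf,HM}. We therefore pass
freely between the two categories.

\section{Two fillings of a homology sphere}

From now on $K$ is the twist knot $5_2$, in the chirality for which its standard
diagram $D$ is positive. We have $g(D)=1$. Put
\[
X=X_{-1}(K),\qquad Y=\partial X .
\]
Then $X$ is simply connected with intersection form $\langle-1\rangle$, and $Y$
is an integral homology sphere. The following fact is proved by handle calculus.

\begin{theorem}[Akbulut~\cite{Akb}; see also~{\cite[Theorem 1.1]{RW}}]
\label{thm:akb}
The oriented manifold $Y$ is also the result of $(-1)$-surgery on the pretzel
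knot $J=P(3,-3,-8)$.
\end{theorem}

\begin{lemma}\label{lem:C}
The manifold $Y$ is the oriented boundary of a compact contractible smooth
four-manifold $C$ such that both $C$ and $-C$ embed in $B^4$ preserving
orientation.
\end{lemma}
\begin{proof}
A band move between the first two columns turns $J$ into a two-component unlink.
Hence $J$ bounds a ribbon disc whose exterior $E$ has one 0-handle, two 1-handles
and one 2-handle. The boundary of $E$ is the $0$-surgery on $J$.

Obtain $C$ from $E$ by attaching a $(+1)$-framed 2-handle along a meridian of
$J$. Blowing down the meridian in the surgery diagram shows that $\partial C$ is
the $(-1)$-surgery on $J$, which is $Y$. The meridian normally generates
$\pi_1(E)$, and $\chi(C)=1$, so $C$ is contractible. The new handle cancels a
1-handle. Thus $C$ has a single 1-handle and a single 2-handle, and Mazur's
argument~\cite{Maz} gives $C\times[0,1]\cong B^5$. So $C$ embeds in $S^4$,
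missing a point, and hence in $B^4$. Composing with a reflection embeds $-C$.
\end{proof}

We also use a relative form of Freedman's theorem~\cite{Fre,Boy}. Suppose two
compact, simply connected, oriented smooth four-manifolds are bounded by integral
homology spheres and have isomorphic intersection forms. Then any
orientation-preserving homeomorphism of their boundaries extends to a
homeomorphism of the manifolds. In our case this gives the next statement.

\begin{corollary}\label{cor:homeo}
The identity of $Y$ extends to a homeomorphism $\varphi\colon X\to C\#\CPb$.
\end{corollary}

\section{The reflection construction}

Fix $n\geq1$. By a theorem of Przytycki and \'Swi\c{a}tkowski~\cite{PS}, any PL
triangulation of $Y$ has a subdivision that is flag and in which every cycle of
four edges has a diagonal. Choose such a triangulation with a vertex set $S$ so
large that $2^{|S|-1}\geq n$. The right-angled Coxeter group
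\[
W=\langle\, S \mid s^2=1 \text{ for } s\in S,\ \ st=ts \text{ for each edge }
\{s,t\}\,\rangle
\]
is then word-hyperbolic~\cite{Mou}. Let $\ell$ be its length function, and let
$\Gamma$ be the kernel of the abelianisation $W\to(\Z/2)^S$.

For $s\in S$, let $Y_s\subset Y=\partial C$ be the closed star of $s$ in the
barycentric subdivision. Define
\[
\mathcal U=(W\times C)/\!\sim,\qquad (w,y)\sim(ws,y)\quad\text{for } y\in Y_s .
\]
The images $wC$ of the sets $\{w\}\times C$ are called \emph{chambers}.

\begin{theorem}[Davis~\cite{Dav,DavBook}]\label{thm:davis}\leavevmode
\begin{enumerate}
\item The space $\mathcal U$ is a PL four-manifold without boundary, on which $W$
      acts properly. It can be oriented so that the chamber $wC$ is a copy of
      $(-1)^{\ell(w)}C$.
\item List the elements $w_1,w_2,\dots$ of $W$ in order of non-decreasing length,
      and let $\mathcal U_m$ be the union of the first $m$ chambers. Then
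      $\mathcal U_m$ is a compact manifold. For $m>1$ it is obtained by gluing
      $w_mC$ to $\mathcal U_{m-1}$ along a three-ball in the boundary of each.
      Every compact subset of $\mathcal U$ lies in the interior of some
      $\mathcal U_m$.
\item The group $\Gamma$ acts freely on $\mathcal U$ and preserves its
      orientation.
\end{enumerate}
\end{theorem}

The ball in (2) is the union of the $Y_s$ with $\ell(w_ms)<\ell(w_m)$. These
vertices span a simplex, and the union is a regular neighbourhood of it.

Since $C$ is contractible, so is $\mathcal U$. Therefore
\[
N=\mathcal U/\Gamma
\]
is a closed, oriented, aspherical four-manifold. Its fundamental group $\Gamma$
has finite index in $W$ and so is word-hyperbolic. The chambers of $N$ are
indexed by $(\Z/2)^S$. Call a chamber \emph{even} if its index has an even number
of non-zero coordinates. There are at least $n$ even chambers. Each of them, and
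each of its lifts to $\mathcal U$, is a copy of $C$ with its given orientation.

Removing an open collar from a chamber leaves a smaller copy of $C$, which we
call the \emph{core} of the chamber. Fix $n$ distinct even chambers of $N$.

\begin{definition}\label{def:M}
For $0\leq a\leq n$ and $b\geq0$, let $M(a,b)$ be the closed oriented smooth
manifold obtained from $N$ in two steps. First replace the cores of the first $a$
chosen chambers by copies of $X$, glued by the identity of $Y$. Then take the
connected sum with $b$ copies of $\CPb$, at points in the interiors of chambers.
\end{definition}

By Corollary~\ref{cor:homeo}, $M(a,b)$ is homeomorphic to $N\#(a+b)\CPb$.

\section{The universal cover}

\begin{definition}
Let $M$ be a closed oriented smooth four-manifold with universal cover
$\widetilde M$. Denote by $\mathcal E(M)$ the set of classes
$e\in H_2(\widetilde M;\Z)$ with $e\cdot e=-1$, taken modulo sign and deck
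transformations. Let $\mathcal E_s(M)\subset\mathcal E(M)$ consist of the classes
represented by smoothly embedded spheres.
\end{definition}

An orientation-preserving homeomorphism induces a bijection of the sets
$\mathcal E$. If it is a diffeomorphism, this bijection preserves $\mathcal E_s$.

\begin{proposition}\label{prop:count}
Let $M$ be a connected $d$-fold cover of $M(a,b)$, with $d$ finite. The
intersection form of $\widetilde M$ is negative definite, and
\[
|\mathcal E(M)|=d(a+b),\qquad |\mathcal E_s(M)|=db .
\]
\end{proposition}
\begin{proof}
Carry out the two steps of Definition~\ref{def:M} equivariantly in $\mathcal U$,
and call the result $\mathcal V$. It is a regular cover of $M(a,b)$ with deck
group $\Gamma$. Both steps take place in the interiors of chambers, so the
exhaustion in Theorem~\ref{thm:davis}(2) gives an exhaustion of $\mathcal V$ by
compact manifolds $\mathcal V_m$.

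Let $B=X_{-1}(U)$ be the trace of the unknot, which is $\CPb$ with an open ball
removed. Taking the connected sum with $\CPb$ is the same as taking the boundary
connected sum with $B$. Hence each $\mathcal V_m$ is an oriented boundary
connected sum of copies of
\[
X,\qquad B,\qquad C,\qquad -C .
\]
No copy of $-X$ occurs, because only even chambers were replaced.

All these pieces are simply connected, so $\mathcal V=\widetilde M$. The group
$H_2(\mathcal V)$ is free, with one basis element for each copy of $X$ and each
copy of $B$. These elements are pairwise orthogonal and have square $-1$. The
form is therefore negative definite, and the only classes of square $-1$ are the
basis elements and their negatives. The group $\Gamma$ permutes the copies of $X$
and $B$ freely, with $a$ orbits of the first kind and $b$ of the second. The
subgroup $\pi_1(M)$ has index $d$, so it has $da$ and $db$ orbits. This gives the
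first formula.

The generator of a copy of $B$ is represented by a smooth sphere. It remains to
show that the generator $e$ of a copy of $X$ is not. Such a sphere would lie in
the interior of some $\mathcal V_m$, and would represent $e$ there, because
$H_2(\mathcal V_m)\to H_2(\mathcal V)$ is injective. Let $Z$ be the boundary
connected sum of those summands of $\mathcal V_m$ that are copies of $X$ or $B$.

We claim that $\mathcal V_m$ embeds in $Z$, inducing the obvious isomorphism on
$H_2$. Shrink $Z$ away from its boundary. By Lemma~\ref{lem:C}, the remaining
summands $\pm C$ can be placed, preserving orientation, in disjoint balls in the
vacated collar. Their complement in the collar is connected, so they can be
joined to the shrunken copy of $Z$ by disjoint 1-handles. This proves the claim.

We obtain a smooth sphere in $Z$ representing the generator of a summand
$X_{-1}(K)$. But $Z$ is a boundary connected sum of $(-1)$-traces of knots with
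positive diagrams. By Theorem~\ref{thm:genus}, every connected surface in this
class has genus at least $g(D)=1$. This is a contradiction.
\end{proof}

\section{The proof of the Main Theorem}

\begin{proof}[Proof of the Main Theorem]
Put $M_k=M(n-k,k)$ for $0\leq k\leq n$. These manifolds are homeomorphic to
$N\# n\CPb$, and $M_n$ is equal to it.

All their universal covers have non-zero negative definite intersection forms,
and the same holds after adding copies of $\CPb$. Every diffeomorphism between
manifolds appearing in (1) or (2) must therefore preserve orientation.

By Proposition~\ref{prop:count}, every connected finite cover $M$ of $M_k$
satisfies
\[
|\mathcal E_s(M)|\,/\,|\mathcal E(M)|=k/n .
\]
This proves (1). Next, $M_k\# m\CPb=M(n-k,k+m)$, and the set $\mathcal E_s$ of
this manifold has $k+m$ elements. This proves (2).

Finally, a smoothly embedded sphere in $M_0$ lifts to an embedded sphere in the
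universal cover with the same normal bundle. Its self-intersection is not $+1$,
by definiteness. It is not $-1$, because $\mathcal E_s(M_0)$ is empty. This
proves (3).
\end{proof}

The same count obstructs the smoothing of maps.

\begin{corollary}
For $n=2$, the closed manifold $M_1$ has an orientation-preserving
self-homeomorphism that is not homotopic to a diffeomorphism.
\end{corollary}
\begin{proof}
We may assume that the first chosen chamber of $M_1$ has core $X$ and the second
has core $C\#\CPb$. The group $W/\Gamma=(\Z/2)^S$ acts on $N$. The sum of the
indices of the two chambers is an orientation-preserving involution that
exchanges them. Use this involution outside the two cores, and use $\varphi$ and
$\varphi^{-1}$ on them. The resulting homeomorphism exchanges the two elements of
$\mathcal E(M_1)$, and so does any homeomorphism homotopic to it. Exactly one of
these elements lies in $\mathcal E_s(M_1)$.
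\end{proof}

\chapter{Loose ends}\label{ch:ends}

The proof depends on the fundamental group in an essential way. The surface we
wish to exclude is lifted to a cover in which every compact set embeds in a
2-handlebody. A simply connected closed manifold offers no such cover.

\begin{problem}
Detect an exotic closed simply connected four-manifold with Khovanov homology.
\end{problem}

We applied Khovanov homology to the universal covers of the $M_k$. We have not
computed the skein lasagna modules of the closed manifolds themselves, and we do
not know whether they differ.

\begin{problem}
Do the skein lasagna modules of $M_0$ and $M_n$ distinguish them?
\end{problem}

The number of smooth structures in the Main Theorem is unbounded but finite, and
$N$ depends on it. Moreover the manifolds $M_k$, unlike $N$, are not aspherical.

\begin{problem}
Without gauge theory, find a closed orientable four-manifold with infinitely many
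smooth structures, and find an exotic closed aspherical one.
\end{problem}

Finally, we worked modulo~$2$, where the even and odd specialisations of the
generalised complex of~\cite{Put} coincide. The signs that separate them played
no part.

\begin{problem}
Does odd Khovanov homology with integer coefficients distinguish smooth
structures on closed four-manifolds that the mod~$2$ theory does not?
\end{problem}

\begin{thebibliography}{99}

\bibitem{Akb} S.~Akbulut, \emph{An exotic 4-manifold}, J. Differential Geom.
\textbf{33} (1991), 357--361.

\bibitem{BN} D.~Bar-Natan, \emph{Khovanov's homology for tangles and
cobordisms}, Geom. Topol. \textbf{9} (2005), 1443--1499.

\bibitem{Boy} S.~Boyer, \emph{Simply-connected 4-manifolds with a given
boundary}, Trans. Amer. Math. Soc. \textbf{298} (1986), 331--357.

\bibitem{CS} S.~Cappell and J.~Shaneson, \emph{Some new four-manifolds}, Ann. of
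Math. \textbf{104} (1976), 61--72.

\bibitem{Cerf} J.~Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de
dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. \textbf{53}, Springer,
1968.

\bibitem{CK} B.~Cooper and V.~Krushkal, \emph{Categorification of the
Jones--Wenzl projectors}, Quantum Topol. \textbf{3} (2012), 139--180.

\bibitem{Dav} M.~Davis, \emph{Groups generated by reflections and aspherical
manifolds not covered by Euclidean space}, Ann. of Math. \textbf{117} (1983),
293--324.

\bibitem{DavBook} M.~Davis, \emph{The geometry and topology of Coxeter groups},
Princeton University Press, 2008.

\bibitem{DHHRS} M.~Davis, K.~Hayden, J.~Huang, D.~Ruberman and N.~Sunukjian,
\emph{Exotic aspherical 4-manifolds}, arXiv:2411.19400.

\bibitem{Don} S.~Donaldson, \emph{Irrationality and the $h$-cobordism
conjecture}, J. Differential Geom. \textbf{26} (1987), 141--168.

\bibitem{Fre} M.~Freedman, \emph{The topology of four-dimensional manifolds},
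J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem{HS} K.~Hayden and I.~Sundberg, \emph{Khovanov homology and exotic
surfaces in the 4-ball}, J. Reine Angew. Math. \textbf{809} (2024), 217--246.

\bibitem{HM} M.~Hirsch and B.~Mazur, \emph{Smoothings of piecewise linear
manifolds}, Ann. of Math. Studies \textbf{80}, Princeton University Press, 1974.

\bibitem{Kho} M.~Khovanov, \emph{A categorification of the Jones polynomial},
Duke Math. J. \textbf{101} (2000), 359--426.

\bibitem{Lee} E.~S.~Lee, \emph{An endomorphism of the Khovanov invariant}, Adv.
Math. \textbf{197} (2005), 554--586.

\bibitem{Man} C.~Manolescu, \emph{From knots to four-manifolds},
arXiv:2601.05425.

\bibitem{Maz} B.~Mazur, \emph{A note on some contractible 4-manifolds}, Ann. of
Math. \textbf{73} (1961), 221--228.

\bibitem{MW} J.~Migdail and S.~Wehrli, \emph{Functoriality of odd and
generalized Khovanov homology in $\mathbb{R}^3\times I$}, arXiv:2410.23455.

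\bibitem{MWW} S.~Morrison, K.~Walker and P.~Wedrich, \emph{Invariants of
4-manifolds from Khovanov--Rozansky link homology}, Geom. Topol. \textbf{26}
(2022), 3367--3420.

\bibitem{Mou} G.~Moussong, \emph{Hyperbolic Coxeter groups}, Ph.D. thesis, The
Ohio State University, 1988.

\bibitem{ORS} P.~Ozsv\'ath, J.~Rasmussen and Z.~Szab\'o, \emph{Odd Khovanov
homology}, Algebr. Geom. Topol. \textbf{13} (2013), 1465--1488.

\bibitem{PS} P.~Przytycki and J.~\'Swi\c{a}tkowski, \emph{Flag-no-square
triangulations and Gromov boundaries in dimension 3}, Groups Geom. Dyn.
\textbf{3} (2009), 453--468.

\bibitem{Put} K.~Putyra, \emph{Cobordisms with chronologies and a generalisation
of the Khovanov complex}, Master's thesis, Jagiellonian University, 2008,
arXiv:1004.0889.

\bibitem{Ras} J.~Rasmussen, \emph{Khovanov homology and the slice genus},
Invent. Math. \textbf{182} (2010), 419--447.

\bibitem{RW} Q.~Ren and M.~Willis, \emph{Khovanov homology and exotic
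4-manifolds}, arXiv:2402.10452.

\bibitem{Roz} L.~Rozansky, \emph{An infinite torus braid yields a categorified
Jones--Wenzl projector}, Fund. Math. \textbf{225} (2014), 305--326.

\bibitem{San} T.~Sano, \emph{A description of Rasmussen's invariant from the
divisibility of Lee's canonical class}, J. Knot Theory Ramifications \textbf{29}
(2020), 2050037.

\bibitem{Tur} P.~Turner, \emph{Calculating Bar-Natan's characteristic two
Khovanov homology}, J. Knot Theory Ramifications \textbf{15} (2006), 1335--1356.

\end{thebibliography}

\end{document}
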